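\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}{Definition}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Diff}{Diff}
\def\cA{{\mathcal A}}
\def\cG{{\mathcal G}}
\def\cK{{\mathcal K}}
\def\cN{{\mathcal N}}
\def\cU{{\mathcal U}}
\def\cV{{\mathcal V}}
\def\cY{{\mathcal Y}}
\def\TT{{\mathbb T}}
\def\ZZ{{\mathbb Z}}
\def\NN{{\mathbb N}}
\def\vep{\varepsilon}

\title[Generic finiteness and stability of physical measures]{Generic finiteness and stability of physical measures under a dominated splitting}
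\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study diffeomorphisms with a dominated splitting $E\oplus F$ such that $F$ expands volume. No uniformly hyperbolic bundle and no sign condition on Lyapunov exponents is assumed. On a $C^1$ open and dense set of such maps there are finitely many quasi-attractors. Every $C^2$ map in this set, and also the $C^1$ generic map, has finitely many hyperbolic physical measures, which describe almost every orbit and are statistically and stochastically stable. It follows that a $C^1$ generic diffeomorphism of a three-manifold has these properties unless it has infinitely many sinks or sources.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed Riemannian manifold of dimension $d$, with volume $m$. The \emph{empirical measures} of an orbit $x=x_0,x_1,\dots$ are
$$e_n(x)=\frac1n\sum_{t=0}^{n-1}\delta_{x_t}.$$
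An invariant probability $\mu$ of a diffeomorphism $f$ is \emph{physical} if its \emph{basin} $\{x:e_n(x)\to\mu\}$ has positive volume. Palis \cite{Pa} conjectured that a typical system has finitely many attractors and physical measures, that their basins cover almost every point, and that they are stable under small random perturbations.

A splitting $T_\Lambda M=E\oplus F$ over a compact invariant set into non-zero invariant bundles is \emph{dominated} if $\|Df^n|_E\|\,\|(Df^n|_F)^{-1}\|<1/2$ on $\Lambda$ for some $n$. The bundle $F$ is \emph{volume expanding} if $|\det Df^n|_F|>2$ on $\Lambda$ for some $n$. Partially hyperbolic sets with an unstable bundle have such a splitting, and so do all robustly transitive diffeomorphisms \cite{BDP}. These systems may generically have no attractor in the usual sense \cite{BLY,BS}. We therefore use \emph{quasi-attractors}: chain recurrence classes with a basis of trapping neighborhoods.

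Under a dominated splitting, the limits of the empirical measures of almost every point satisfy $h_\mu(f)\ge\int\log|\det Df|_F|\,d\mu$ \cite{CCE}. Gan, F.~Yang, J.~Yang and Zheng \cite{GYYZ} extended this to limits taken along sequences of maps converging to $f$ in $C^1$. Hence $f$ is statistically stable whenever only one measure satisfies the inequality. This leaves open how common physical measures and statistical stability are.

The general existence theorems assume something about the center exponents; see \cite{BoV,ABV,CYZ} and the recent papers \cite{CM,COSY}. Generic results are known for hyperbolic attractors \cite{Q} and for partially hyperbolic surface endomorphisms \cite{Ts}. Crovisier, Potrie and Sambarino \cite{CPS} proved generic finiteness of quasi-attractors for partially hyperbolic diffeomorphisms with one-dimensional center. For conservative maps with a dominated splitting, density of stable ergodicity has been announced by J.~Rodriguez Hertz \cite{RH}.

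We show that domination and volume expansion generically give the whole of Palis' picture. Throughout, \emph{generic} means belonging to a suitable residual subset of $\Diff^1(M)$.

\begin{main}\label{m.A}
Let $f$ be generic, and let $\Lambda$ be a compact invariant set with a dominated splitting $E\oplus F$, where $F$ is volume expanding. There are a compact neighborhood $U$ of $\Lambda$, a $C^1$ neighborhood $\cU$ of $f$ and an integer $i_0\ge0$ such that every map in $\cU$ has exactly $i_0$ quasi-attractors in $U$. Moreover, if $h=f$, or if $h\in\cU$ is $C^2$, the following holds.
\begin{enumerate}
\item There are ergodic physical measures $\mu^h_1,\dots,\mu^h_{i_0}$ whose basins cover almost every point with forward orbit in $U$. They are hyperbolic, satisfy Pesin's entropy formula, and their unstable bundles dominate their stable bundles. For $h=f$ their supports are the $i_0$ quasi-attractors, which are homoclinic classes.
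\item Given neighborhoods $\cV_i$ of the $\mu_i^h$, there is a $C^1$ neighborhood of $h$ with the following property. For every sequence $(g_t)$ in it, and almost every $x$ whose orbit $x_{t+1}=g_t(x_t)$ stays in $U$, the measures $e_n(x)$ eventually stay in one of the $\cV_i$.
\end{enumerate}
\end{main}

For constant sequences, (2) is statistical stability in the sense of \cite{GYYZ}. For random sequences it is stochastic stability.

\begin{maincor}\label{m.B}
Among the diffeomorphisms with a dominated splitting $TM=E\oplus F$ and volume expanding $F$, there is a $C^1$ open and dense set in which every $C^2$ map has finitely many hyperbolic physical measures, with basins of full total volume. These measures are statistically and stochastically stable.
\end{maincor}

\begin{maincor}\label{m.C}
A generic diffeomorphism of a closed three-manifold either has infinitely many sinks or sources, or has finitely many physical measures which describe almost every orbit and are statistically and stochastically stable.
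\end{maincor}

\begin{remark}
Volume expansion is used in an essential way. We do not treat generic diffeomorphisms without it, and we do not prove Corollary~\ref{m.C} in higher dimension.
\end{remark}

We replace the entropy inequality by a large deviation rate, measured either on disks tangent to $F$ in forward time or on disks tangent to $E$ in backward time. Measures of rate zero are called visible (Section~\ref{s.2}). To make them hyperbolic we adapt the conservative perturbations of Bochi--Viana \cite{BV} and Baraviera--Bonatti \cite{BB}. The difficulty is that the measures change with the map and may avoid the places where the perturbation works. The same difficulty is addressed in \cite{RH}, for uniformly expanding laminations. Here we choose the perturbation at random and use high moments to control all disks at once (Section~\ref{s.3}), in the spirit of Tsujii's transversality estimates \cite{Ts}. The decomposition in Proposition~\ref{p.LD} is modeled on the neutral blocks of \cite{BCS}.

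\section{Properties of visible measures}\label{s.2}

\subsection{Frames}
Let $\Lambda(f,U)$ be the maximal invariant set in a compact set $U$. A \emph{frame} is a dominated splitting $E\oplus F$ over $\Lambda(f,U)$ together with a direction of time:
\begin{center}
\begin{tabular}{|c|c|c|c|c|}\hline
 & $T$ & $V$ & $W$ & $J$\\\hline
forward & $f$ & $F$ & $E$ & $1$\\\hline
backward & $f^{-1}$ & $E$ & $F$ & $|\det DT|$\\\hline
\end{tabular}
\end{center}
Thus $V$ dominates $W$ under $T$. In a backward frame we identify perturbations of $f$ with their inverses. Put $\phi=\log J-\log|\det DT|_V|$, extended continuously. In both cases $\int\phi\,d\nu=-\int\log|\det Df|_F|\,d\nu$ for invariant $\nu$. An ergodic measure is \emph{expanding} in the frame if all its $T$-exponents along $V$ are positive.

A \emph{gauge} is a continuous function $a$ such that, for every ergodic $\nu$, the integral $\int a\,d\nu$ lies strictly between the exponents along $W$ and those along $V$. For large $L$ and small $\gamma'>0$, the function
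\begin{equation}\label{e.gauge}
-\tfrac1L\log\|(DT^L|_V)^{-1}\|-\gamma'
\end{equation}
is a gauge. So $\nu$ is expanding exactly when $\int a\,d\nu>0$ for some gauge.

Fix a gauge. The cocycle $e^{-a}DT$ is uniformly hyperbolic. Hence there are $\gamma>0$, a metric, and thin invariant cones around $V$ and $W$, in which vectors grow at least by $e^{a+\gamma}$ and at most by $e^{a-\gamma}$, respectively. Shrinking $U$, we assume this on a neighborhood of $U$, for all maps $C^1$ near $T$. A \emph{disk} is a small $C^1$ graph of dimension $\dim V$ tangent to the $V$-cone. Disks and $U$ are enlarged slightly when necessary.

We iterate sequences $g=(g_t)$ of such maps, writing $x_t=g^t(x)$. All orbit segments are assumed to lie in $U$ and are identified with their initial points. We write $S_n$ for Birkhoff sums and $J_n=\exp S_n\log J$.

A family of sequences $g^{(i)}$ is \emph{admissible} if it converges uniformly to $T$ in $C^0$ and has the following property. For each $\eta>0$ there is $C$ such that, for large $i$, the Jacobians of $Dg^n$ on $TM$ and on any $(\dim V)$-plane in the $V$-cone agree, up to a factor $Ce^{\eta n}$, with the products of $|\det DT|$ and of $|\det DT|_V|$ along the orbit. We write $\lesssim$ for inequalities up to such a factor. Convergence in $C^1$ implies admissibility, so an exponential bound for all admissible families holds uniformly on a $C^1$ neighborhood of $T$.

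For a set $Y$ of segments of length $n$, put
$$\Vol_n(Y)=\sup_{\text{disks }D}\int_{D\cap Y}J_n\,dm_D,\qquad \Leb_n(Y)=\int_YJ_n\,dm .$$
Up to $\lesssim$, the number $\Leb_n(Y)$ is the volume of the initial points of these segments when they are read in the direction of $f$. So it does not depend on the frame. By Fubini's theorem,
\begin{equation}\label{e.leb}
\Leb_n(Y)\lesssim\min\{1,\Vol_n(Y)\}.
\end{equation}

\begin{definition}
The \emph{rate} of an ergodic measure $\nu$ in a frame is
$$\pi(\nu)=\inf\ \limsup_{n\to\infty}\frac1n\log\Vol_n\{T\text{-segments in }U'\text{ with }e_n\in\cV\},$$
where the infimum is over neighborhoods $U'$ of $\supp\nu$ and $\cV$ of $\nu$. We call $\nu$ \emph{visible} if, in some frame around its support, it is expanding, $\int\phi\,d\nu<0$ and $\pi(\nu)\ge0$.
\end{definition}

The rate is a bounded Borel function, independent of the metric and cones. In a forward frame $\pi\le0$. A periodic measure has $\pi\le\int\phi\,d\nu$, so it is not visible.

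The next fact follows by compactness, because ergodic measures are extreme points.
\begin{itemize}
\item[(E)] Let $\nu$ be ergodic. Suppose a segment of a sequence $C^0$ near $T$ has empirical measure close enough to $\nu$, and consider disjoint, sufficiently long subsegments. Those whose empirical measures lie outside a given neighborhood of $\nu$ fill an arbitrarily small proportion of the segment.
\end{itemize}

\subsection{Hyperbolic times}
Call $n$ a \emph{hyperbolic time} of $y$ if $\sum_{k\le t<n}a(y_t)\ge0$ for all $0\le k<n$. If $y$ lies in a disk, it then has a \emph{pre-ball} $P_r(y)$ of order $n$ in that disk \cite{ABV}. This set is mapped by $g^n$ onto a disk of radius $r$ around $y_n$, and its points satisfy $d(z_t,y_t)\le re^{-\gamma(n-t)/2}$.

Fix a small $\rho$. A \emph{neighbor} of a segment is one satisfying this last inequality with $r=10\rho$, and $Y^*$ is the set of neighbors of elements of $Y$. Passing to a neighbor changes Birkhoff sums of continuous functions by $o(n)$. It preserves hyperbolic times if $a$ is replaced by $a+s$, where $s$ tends to zero with $\rho$. Our estimates are stable under this change, which we make a bounded number of times without comment.

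\begin{lemma}\label{l.prod}
If $n$ is a hyperbolic time for all points of $Y$, then for every disk $D$,
$$\int_{D\cap Y}J_{n+n'}\ \lesssim\ \int_{D\cap Y^*}J_n\ \cdot\sup_{y\in D\cap Y}\int_{g^n(Y\cap P_{2\rho}(y))}J_{n'} .$$
Here $Y^*$ and $\lesssim$ refer to the first $n$ steps.
\end{lemma}

\begin{proof}
Take a maximal family of disjoint pre-balls $P_\rho(y)$ with $y\in D\cap Y$. They lie in $Y^*$, and their doubles cover $D\cap Y$. Change variables by $g^n$ on each double. The factor that appears is comparable to $e^{S_n\phi(y)}$, hence to $\int_{P_\rho(y)}J_n$.
\end{proof}

A \emph{gap} is a segment between consecutive hyperbolic times. Its proper initial sums of $a$ are negative, and its total sum is bounded.

\begin{lemma}\label{l.gap}
Let $Y$ be a set of gaps of large length $n$. Then $\Vol_n(Y^*)\lesssim\Leb_n(\tilde Y)\lesssim1$, where $\tilde Y$ consists of nearby segments on which all initial sums of $a-s$ are negative.
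\end{lemma}

\begin{proof}
For $y\in Y^*$, pull back a small graph through $y_n$ tangent to the $W$-cone. The bound on initial sums gives such a graph of fixed small size through $y$, whose points approach the orbit of $y$ exponentially up to time $n$. Foliate a neighborhood of $y$ smoothly by disks. In each leaf take the pre-ball of radius $\rho/10$ around its intersection with the graph. Their union $R(y)$ lies in $\tilde Y$, and $\Leb_n(R(y))\gtrsim e^{S_n\phi(y)}$.

Two points of a disk whose orbits stay $\rho/2$-close up to a hyperbolic time lie in a common pre-ball. So points of one disk with disjoint $P_\rho(y)$ have disjoint $R(y)$. Now sum over a maximal such family.
\end{proof}

\subsection{Large deviations}
We write $\nu_x$ for the ergodic component of $x$, and $|\mu|$ for total mass.

\begin{proposition}\label{p.LD}
Let $g^{(i)}$ be admissible, and let $Y_i$ consist of segments ending at a hyperbolic time $n_i\to\infty$. Suppose the neighbors of their gaps of length $\ell$ have $\Vol_\ell\lesssim e^{-\kappa\ell}$, where $\kappa\ge0$. Then, along a subsequence, there are $y_i\in Y_i$ with $e_{n_i}(y_i)\to\mu_0+\mu_1$, where $\mu_0,\mu_1$ are invariant, $\int a\,d\mu_0=0$, $\int a\,d\nu_x\ge0$ for $\mu_1$-almost every $x$, and
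$$\limsup_i\frac1{n_i}\log\Vol_{n_i}(Y_i)\le\int\pi(\nu_x)\,d\mu_1(x)-\kappa|\mu_0| .$$
\end{proposition}

By Lemma~\ref{l.gap}, one may always take $\kappa=0$.

\begin{proof}
Let $\ell_t$ be the length of the gap containing the time $t$. By compactness, we may shrink $Y_i$ and pass to a subsequence, without changing the left side, so that $n_i^{-1}\sum_t\delta_{(y_t,\ell_t)}$ converges on $M\times(\NN\cup\{\infty\})$ uniformly in $y\in Y_i$. Let $\mu_0$ and $\mu_1$ be the projections to $M$ of the parts over $\infty$ and over $\NN$.

Call a gap long if its length exceeds $L_i$, where $L_i\to\infty$ so slowly that the long gaps account for $\mu_0$. Then $\mu_0$ is invariant and $\int a\,d\mu_0=0$. Hence $\mu_1$ is invariant too. Let $\theta(L_0)>0$ bound the limiting proportion of time in gaps with length in $(L_0,L_i]$, with $\theta(L_0)\to0$ as $L_0\to\infty$. For $L\approx L_0/\sqrt\theta$ we have $S_La\ge-CL_0$ outside a set of $\mu_1$-measure $O(\sqrt\theta)$. Letting $L_0\to\infty$ gives $\int a\,d\nu_x\ge0$.

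Fix $\eta>0$, and $L_0$ with $\theta<\eta$. Use the definition of $\pi$ and the theorems of Birkhoff and Egorov. We get finitely many disjoint compact sets $X_k$, carrying all but $\eta$ of $\mu_1$, and numbers $\pi_k$ within $\eta$ of $\pi(\nu_x)$ on $X_k$, with the following property. For every large $L$, the neighbors of the $T$-segments of length $L$ passing close enough to $X_k$ have $\Vol_L\le e^{(\pi_k+2\eta)L}$. (A neighbor can leave the chosen neighborhood of $\supp\nu_x$ only in its last $O(1)$ steps.) Fix $L\gg L_0/\eta$. By $C^0$ convergence, the same bound holds for $g^{(i)}$ up to a constant.

Cut each segment into long gaps and blocks. A block runs from a hyperbolic time to the first one at least $L$ steps later, or to the start of a long gap if that comes first. Apply Lemma~\ref{l.prod} at every cut, and use the hypothesis on long gaps. If the first $L$ steps of a block pass close to some $X_k$, use the bound above with the least such $\pi_k$. Every other step costs at most a constant factor.

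These other steps, together with the times in blocks that are not close to any $X_k$, fill a proportion $O(\eta)$. The frequencies of visits near the $X_k$ within blocks are $\mu_1(X_k)$, up to a total error $O(\eta)$. Finally, there are at most $e^{\eta n_i}$ choices of cuts and indices. The inequality follows as $\eta\to0$.
\end{proof}

\begin{corollary}\label{c.closed}
\textup{(a)} If $\nu$ is expanding and $e_{n_i}\to\nu$ uniformly on $Y_i$, for an admissible family, then $\limsup n_i^{-1}\log\Vol_{n_i}(Y_i)\le\pi(\nu)$.

\textup{(b)} Suppose that all expanding measures of $T$ have $\pi\le0$. Let $h_i\to T$ in $C^1$, and let $\nu_i$ be ergodic for $h_i$, with non-negative rate and $\int a\,d\nu_i>0$. Every limit of $\nu_i$ has the form $\mu_0+\mu_1$ above, where the components of $\mu_1$ have rate zero. If $\kappa>0$, then $\mu_0=0$.
\end{corollary}

\begin{proof}
Suppose $e_n$ tends to an ergodic measure with $\int a>0$. By (E), the last hyperbolic time is $n-o(n)$, so we can stop there at subexponential cost. In (a), choose such a gauge; ergodicity then forces $\mu_0=0$. In (b), choose segments with $e_{n_i}$ within $1/i$ of $\nu_i$ and $\Vol_{n_i}\ge e^{-n_i/i}$. In both cases apply Proposition~\ref{p.LD}.
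\end{proof}

\begin{lemma}\label{l.ac}
Let $T$ be $C^2$, and let $\nu$ be expanding in a forward frame. Then $\pi(\nu)=0$ if and only if $\nu$ has absolutely continuous conditional measures on the unstable manifolds tangent to $V$.
\end{lemma}

\begin{proof}
Absolute continuity gives a disk containing a positive volume of $\nu$-generic points of $\supp\nu$, so the rate is zero.

Conversely, take a gauge with $\int a\,d\nu>0$. Since $T$ is $C^2$, the distortion on pre-balls is bounded. We claim that, for some $c>0$ and every neighborhood $\cV$ of $\nu$, we have $\Vol_n\{e_n\in\cV\}\ge c$ for infinitely many $n$.

Otherwise fix $\cV$ and a large $n$ for which this fails. Stop each orbit in a disk at its first hyperbolic time after $n$, cover by pre-balls, and repeat in their images. Vitali's argument applies to pre-balls of different orders: if two meet, the one of higher order lies in the triple of the other. So each round multiplies the volume by at most a constant $C_0$ independent of $n$. The factor is at most $C_0c$ if the first $n$ steps of the round have empirical measure near $\nu$. By (E), a segment of length $n'\gg n$ with $e_{n'}$ close to $\nu$ has at least $n'/3n$ rounds, most of the second kind. For $c<(4C_0)^{-2}$ this gives $\pi(\nu)<0$, proving the claim.

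Thus there are subsets $A_n$ of disks, of volume at least $c/2$, on which $e_n\to\nu$. By Pliss' lemma a fixed proportion of times is hyperbolic. As in \cite{ABV}, the measures $\frac1n\sum_{t<n}T^t_*(m_D|\{y\in A_n:t\text{ is hyperbolic}\})$ accumulate on a non-zero measure bounded by an integral of volumes on local unstable manifolds. This measure is also bounded by a multiple of $\nu$. Ergodicity finishes the proof.
\end{proof}

\section{Random perturbations}\label{s.3}

\subsection{Towers and cells}

\begin{lemma}\label{l.tower}
Suppose the periodic orbits of $T$ are hyperbolic. Let $\cK$ be a compact set of invariant probabilities, each giving mass less than $1/4$ to periodic points. For each $H$ there is a compact set $R$ such that $R,\dots,T^{H-1}R$ are disjoint and $\mu(R)\ge1/(8H)$ for all $\mu\in\cK$.
\end{lemma}

\begin{proof}
By \cite[Th\'eor\`eme 3.1]{BC}, there is an open set with $100H$ disjoint iterates, containing a compact set whose interior meets every orbit except those of period less than $100H$. Let $O$ be its union with a small neighborhood of these periodic orbits. Then $\mu(\bigcup_{0\le t<8H}T^{-t}O)<1/2$ on $\cK$. There is a continuous $\zeta:M\to[0,1]$, supported in $O$, such that every forward orbit reaches $\{\zeta=1\}$ in bounded time.

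Following Lindenstrauss \cite{Li}, put $\tau(x)=\sum_{n\ge1}\prod_{0\le t<n}(1-\zeta(T^tx))$. This function is continuous, and $\tau\circ T=\tau-1$ outside $O$. Let $R$ consist of the points that avoid $O$ for $H$ steps and satisfy
$$\tau\in[0,\tfrac12]\cup[H+\tfrac32,H+2]\pmod{2H+2}.$$
Its first $H$ iterates are disjoint. Any point avoiding $O$ for $8H$ steps enters $R$ in fewer than $4H$ steps.
\end{proof}

Let $c_0$ be a large integer depending only on $d$, and let $\Omega$ be an open set whose closure has $c_0H$ disjoint iterates. For small $\delta$, cover $\Omega$ by balls of radius $\delta$ with colors $0,\dots,c_0-1$, so that tripled balls of the same color are disjoint. A ball of color $c$ gives a \emph{cell} $Q$, the image of its triple under $T^{cH}$. The \emph{core} of $Q$ is the image of the concentric closed ball of radius $3\delta/2$. Let $\alpha$ be a cutoff on $Q$, equal to $1$ on the image of the doubled ball, with gradient $O(1/\delta)$. The sets $T^jQ$, for $0\le j<H$ and all cells $Q$, are disjoint.

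Let $\omega=(\omega_Q)$ be independent and uniform in $\TT^d$. In linear coordinates $u$ of an exponential chart on $Q$, put
\begin{equation}\label{e.kick}
k_j(u)=u+\delta^2\,\Xi_j(\alpha(u),\vartheta),\qquad \vartheta=\omega_Q+u/\delta^2 .
\end{equation}
The functions $\Xi_j$, $0\le j\le H$, will come from a finite list independent of $\delta$, with $\Xi_0=0$ and $\Xi_j(0,\cdot)=0$. We also allow the variant $\vartheta=\omega_Q$. Define
$$g_\omega=T^{j+1}k_{j+1}k_j^{-1}T^{-j}\ \text{ on }T^jQ,\qquad g_\omega=T\ \text{ elsewhere}.$$
An orbit enters a cell at most once in $H$ steps. Since points move by $O(\delta^2)$, each visit to $\Omega$ is followed by an entry into a core. The \emph{phase} of an entry is the value of $\vartheta$ there. A \emph{marked segment} is a segment together with its phases.

In the \emph{annealed} dynamics, we replace $\vartheta$ in \eqref{e.kick} by a new independent uniform variable for each cell and each entry time. An orbit starting in $T^jQ$ with $0<j<H$ first finishes this passage under $g_\omega$. After the first $H$ steps, the annealed maps tend to $T$ in $C^1$ as $\delta\to0$. The key observation is that finitely many marked $g_\omega$-orbits have the law of independent annealed ones, as long as no cell is used twice.

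\subsection{One perturbation for all disks}
Fix $K$, and let $\Theta\ge2$ bound the derivatives of our maps and their inverses. Put
$$N=\lceil K\log(1/\delta)\rceil,\qquad \ell=\Big\lfloor\frac{\log(1/\delta)}{3\log\Theta}\Big\rfloor .$$
Let $N'$ be a fixed multiple of $N$ with $e^{-\gamma N'/4}\Theta^{2N}\le\delta^{10}$. A disk is \emph{old} if it is the image of a pre-ball of order at least $N'$ and radius at most $6\rho$. For $N\le n\le2N$, let $\cY_n$ be a set of marked segments of length $n$. Let $Y_n$ be the set of points whose marked $g_\omega$-segment lies in $\cY_n$. Let $Y_n^-$ be the set of points whose $e^{-\gamma N'/2}$-ball lies in $Y_n$.

\begin{proposition}\label{p.hom}
Suppose that, for every $\omega$:
\begin{enumerate}
\item on every disk, the annealed expectation of $\int J_n1_{\cY_n}$ is at most $b_n$;
\item on every old disk and for every $z\in M$, the integral of $J_n$ over the following set is at most $b_n$: the points $y\in Y_n$ for which some $y_t$, $0\le t\le n$, is $\delta^{2/3}$-close to $z$ or to a point $y_{t'}$ with $-N'/2\le t'<t$.
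\end{enumerate}
Then, given $\eta>0$, for small $\delta$ there is $\omega$ such that
$$\int_{D\cap Y_n^-}J_n\le e^{\eta N}b_n$$
for all $n$ and all old disks $D$ of radius at most $4\rho$. This also holds for the old disks of every map close enough to $g_\omega$ in $C^1$.
\end{proposition}

\begin{proof}
Take an $e^{-CN'}$-net in $U$, with $C$ large, and fix a disk $D_x$ through each net point $x$. If $N'$ is a hyperbolic time of $x$, put
$$D_x(\omega)=g_\omega^{N'}\{z\in D_x: d(z_t,x_t)\le5\rho\text{ for }t\le N'\}.$$
Otherwise let $D_x(\omega)$ be empty. By the graph transform, each disk $D$ in the statement lies within $O(e^{-\gamma N'})$ of some $D_x(\omega)$, and projects into it with bounded Jacobian. So it suffices to bound $I=\int_{D_x(\omega)\cap Y_n}J_n$ for $e^{O(N)}$ pairs $(x,n)$.

Fix an integer $k$. Write $I^k$ as an integral over tuples $y^i=g_\omega^{N'}(z^i)$, $1\le i\le k$. Call a tuple fresh if the cells entered by the $y^i$ in $n$ steps are all distinct, and differ from those used in the first $N'$ steps of $x,z^1,\dots,z^k$. By (2), the other tuples contribute at most $Ck^2Nb_nI^{k-1}$. For the times $t'<-N'/2$ we use here that the past of $y^i$ is $\delta$-close to the orbit of $x$. Hence, if $I\ge2Ck^2Nb_n$, fresh tuples contribute at least $I^k/2$.

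Now take expectations. For fixed $z^1,\dots,z^k$, condition on the variables $\omega_Q$ used in the first $N'$ steps of these points and of $x$. They determine the $y^i$, whether $y^i\in D_x(\omega)$, and the Jacobians of $z^i\mapsto y^i$. On the fresh event, the continuations have the law of independent annealed orbits. So the conditional expectation of the integrand is at most $\prod_iw(y^i)$, where $w(y)$ is the annealed expectation of $J_n1_{\cY_n}$ from $y$. The expected contribution of fresh tuples is therefore at most
$$\mathbb E\Big(\int_{D_x(\omega)}w\Big)^k\le b_n^k .$$
By Markov's inequality, $I>e^{\eta N/2}b_n$ has probability at most $2e^{-k\eta N/2}$. For large $k$, the sum of these probabilities over all pairs $(x,n)$ is less than one.
\end{proof}

Volume expansion enters through the next lemma.

\begin{lemma}\label{l.repeat}
Suppose that the segments in $\cY_n$ end at hyperbolic times and have no gap longer than $\ell/4$. Suppose that their subsegments of length $t$ between hyperbolic times satisfy $S_t\phi\le-ct$ for $t\ge\ell/2$, and that the neighbors of these subsegments have $\Vol_t\lesssim e^{\beta t+\theta N}$, where $c>0$ and $\beta,\theta\ge0$. If $\rho$ is small in terms of $c$, then hypothesis \textup{(2)} holds with $b_n\lesssim e^{\beta n+2\theta N-c\ell/4}$.
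\end{lemma}

\begin{proof}
There is an interval of length $\ell$ in $[0,n]$ with $t$ as an endpoint. On it, the orbit is $\delta^{1/3}$-close to the orbit of $z$, or to its own shift by $t-t'$. Choose hyperbolic times $t_1<t_2$ in this interval with $t_2-t_1\ge\ell/2$, and apply Lemma~\ref{l.prod} at both. There are polynomially many choices of times.

On a pre-ball of order $t_1$ in an old disk, the orbit over $[-N',t_1]$ is known up to $12\rho$. Hence over $[t_1,t_2]$ it stays within $12\rho+\ell\delta^{1/3}$ of a prescribed sequence: the orbit of $z$, or the periodic repetition of the preceding $t-t'$ points. At time $t_2$ these orbits lie in one graph of bounded volume. So the middle factor is $\lesssim e^{-c(t_2-t_1)/2}$. The other two factors are bounded by hypothesis.
\end{proof}

A \emph{window} is a segment from a hyperbolic time to the first hyperbolic time at least $N$ steps later. We will cut long segments into windows and apply Lemma~\ref{l.prod} repeatedly. After a bounded initial time, all disks that occur are old. For small $\delta$, the choices of cuts and the losses in that lemma have arbitrarily small exponential rate.

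\subsection{Independence of the frame}

\begin{proposition}\label{p.frames}
Let $f$ be generic and $\nu$ visible. Then $\pi(\nu)\ge0$ in every frame in which $\nu$ is expanding. Equality holds if $\int\phi\,d\nu<0$ in that frame.
\end{proposition}

\begin{proof}
For $U$ and $\cV$ from countable bases, consider the growth rate
$$r_{U,\cV}(h)=\limsup_n\tfrac1n\log\Vol_n\{h\text{-segments in }\operatorname{int}U\text{ with }e_n\in\cV\}.$$
It is a Borel function of $h$ on the open set where the frame persists. So the restrictions of all these functions to some residual set are continuous. Let $f$ belong to this set.

Take a frame in which $\nu$ is expanding, $\int\phi\,d\nu<0$ and $\beta=\pi(\nu)\ge0$. Let $\pi'$ be its rate in any frame in which it is expanding, and put $\beta'=\min\{0,\pi'\}$. We must show $\beta\le\beta'$, so suppose $\beta'<\beta$.

Choose $U$ on which both frames are defined, and a gauge with $\int a\,d\nu>0$. Let $\theta>0$ be small. By Corollary~\ref{c.closed}(a) and \eqref{e.leb}, for sequences near $T$, the long segments with empirical measure near $\nu$ satisfy
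\begin{equation}\label{e.two}
\Vol_t\le e^{(\beta+\theta)t},\qquad\Leb_t\le e^{(\beta'+\theta)t}.
\end{equation}

Let $\Omega$ be a small ball around a non-periodic point of $\supp\nu$. Take $H=1$, the variant $\vartheta=\omega_Q\in[0,1)^d$, and $\Xi_1(\alpha,\vartheta)=\alpha\vartheta$. Then $g_\omega\to T$ in $C^1$ as $\delta\to0$. Put $K=4d/(\beta-\beta')+3$. Let $\cY_n$ consist of the segments ending at a hyperbolic time with $e_n$ in a very small neighborhood $\cV_1$ of $\nu$. By (E), all their subsegments of length at least $\theta N$ have empirical measure near $\nu$. In particular, they have no gap longer than $\ell/4$, and they enter a core before time $2\theta N$.

After the first entry into a core, the annealed position has density $O(\delta^{-2d})$ with respect to $m$. By \eqref{e.two}, the expectation in hypothesis (1) is at most $\delta^{-2d}e^{(\beta'+C\theta)n}$. Lemma~\ref{l.repeat} bounds the integral in hypothesis (2) by $e^{(\beta+C\theta)n-c\ell/4}$. Thus there is $\Delta>0$, independent of small $\theta$ and $\delta$, such that Proposition~\ref{p.hom} gives the bound $e^{(\beta-\Delta)n}$ on old disks.

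Choose a much smaller basic neighborhood $\cV$ of $\nu$, independent of $\delta$. By (E), a long segment with empirical measure in $\cV$ is filled, up to a small proportion, by windows of length at most $2N$ with empirical measure well inside $\cV_1$. The remaining steps cost a constant factor each. Hence $r_{U,\cV}(h)\le\beta-\Delta/2$ for all $h$ near $g_\omega$. Since $r_{U,\cV}(T)\ge\beta$, this contradicts continuity.
\end{proof}

\section{Proof of the main theorem}\label{s.4}

Call an ergodic measure \emph{regular} if it is hyperbolic and its splitting $E^s\oplus E^u$ is dominated. In Section~\ref{s.41} we show that regular visible measures live on quasi-attractors. In Sections~\ref{s.42} and~\ref{s.43} we show that visible measures are generically regular. Theorem~\ref{m.A} follows in Section~\ref{s.44}.

We use these generic properties from \cite{BC,ABCDW}. Periodic orbits are hyperbolic. The chain class of a periodic orbit $P$ is its homoclinic class, and it is a quasi-attractor if it contains $W^u(P)$. If $P'$ is a periodic orbit in that class with $\dim W^u(P')\ge\dim W^u(P)$, then $W^u(P')$ meets $W^s(P)$ transversally.

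\subsection{Regular measures}\label{s.41}

\begin{lemma}\label{l.persist}
Let $f$ be generic, and let $\nu$ be expanding of rate zero in a forward frame. Given neighborhoods of $\nu$ and of its support, every $h$ near $f$ has an expanding ergodic measure of rate zero which lies in the first and is supported in the second.
\end{lemma}

\begin{proof}
Take a small $U$ and a gauge with $\int a\,d\nu>0$. For continuous $\psi\le a$, consider
$$h\mapsto\max\Big\{0,\ \sup\int\psi\,d\nu'\Big\},$$
with the supremum over the ergodic measures of $h$ in $U$ of rate zero. This function is upper semi-continuous by Corollary~\ref{c.closed}(b), since $\int\psi\,d\mu_0\le0$. So it is continuous at $f$, for countable dense families of $U$, $a$ and $\psi$.

Take $\psi$ close to $a-A\chi$, with $A$ large. Here $\chi$ is continuous with values in $[0,1]$, vanishes where $e_L$ is very close to $\nu$, and equals $1$ where $e_L$ is outside a given small neighborhood of $\nu$. For large $L$ we have $\int\psi\,d\nu>0$. Any invariant measure $\nu'$ of a nearby map with $\int\psi\,d\nu'>0$ is close to $\nu$ and has $\int a\,d\nu'>0$.
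\end{proof}

\begin{lemma}\label{l.regular}
Let $f$ be generic and let $\mu$ be regular and visible. Use the forward frame with $V=E^u$ near $\supp\mu$, and a gauge with $\int a\,d\mu>0$. There are a periodic orbit $P$, and arbitrarily small neighborhoods $\cV(\mu)$ of $\mu$ and $\cU(\mu)$ of $f$, with the following properties.
\begin{enumerate}
\item[(a)] Each $C^2$ map $h\in\cU(\mu)$ has exactly one ergodic measure $\mu^h\in\cV(\mu)$ of rate zero in this frame. It is a hyperbolic SRB measure.
\item[(b)] The support of $\mu$ is a quasi-attractor and the homoclinic class of $P$. It carries no other regular visible measure. For $h\in\cU(\mu)$, every quasi-attractor near $\supp\mu$ with an invariant measure in $\cV(\mu)$ contains the continuation $P_h$.
\item[(c)] Let $h_i\in\cU(\mu)$ be $C^2$ and converge to $f$ in $C^0$. Let $\nu_i$ be ergodic of rate zero for $h_i$, with $\nu_i\to\nu\ge t\mu$ for some $t>0$. If all components of $\nu$ have $\int a\ge c>0$, then $\nu_i=\mu^{h_i}$ for large $i$.
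\end{enumerate}
\end{lemma}

\begin{proof}
By Proposition~\ref{p.frames}, $\pi(\mu)=0$ in this frame. Take a second gauge $a^-$ with negative integral. Replace both gauges by long Birkhoff averages, so that they are nearly constant in $L^1(\mu)$.

The \emph{block} is the set where all backward sums of $a$ are positive and all forward sums of $a^-$ are negative. Its points have unstable and stable disks of uniform size. By the maximal ergodic theorem, the block has measure greater than $9/10$ for every invariant measure near $\mu$ of a map near $f$. A long, nearly closed $\mu$-typical segment with endpoints in the block is shadowed by a periodic orbit $P$ \cite{Gan}. This orbit has invariant manifolds of uniform size where the segment visits the block. We obtain an open set $O$ with $\mu(O)>4/5$ such that, for $h$ near $f$, the uniform unstable disks centered in $O$ cross $W^s(P_h)$, and the uniform stable disks cross $W^u(P_h)$. Every invariant measure near $\mu$ charges the part of the block in $O$. This gives the last assertion of (b).

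For $C^2$ maps $h$, Lemmas~\ref{l.persist} and~\ref{l.ac} give a hyperbolic SRB measure $\mu^h$ near $\mu$. Its support contains $W^u(P_h)$, by the inclination lemma. By absolute continuity of the stable lamination, its basin meets in positive volume every disk $C^1$ close to a suitable disk in $W^u(P_h)$. Hopf's argument, as in \cite{BoV}, now gives:
\begin{itemize}
\item[(H)] An ergodic measure with absolutely continuous conditional measures on unstable manifolds that cross $W^s(P_h)$ transversally equals $\mu^h$.
\end{itemize}
If these manifolds have dimension greater than $\dim V$, one foliates them by disks near the crossing and uses Fubini's theorem. This proves (a).

As $h\to f$, Lemma~\ref{l.persist} places $\supp\mu^h$ in any given neighborhood of $\supp\mu$. Hence $W^u(P)\subset\supp\mu$. Since $\supp\mu$ is transitive, it is the class of $P$, and it is a quasi-attractor. Let $\mu'$ be another regular visible measure on it, with periodic orbit $P'$. By symmetry, assume its unstable dimension is at least that of $\mu$. Then $W^u(P'_h)$ crosses $W^s(P_h)$, so (H) gives $(\mu')^h=\mu^h$. Letting $h\to f$ gives $\mu'=\mu$.

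For (c), choose $L$ with $\int(c-S_La/L)^+d\nu<tc/10$. Apply the maximal ergodic theorem to $\nu_i$. Outside a set of measure $t/4$, all backward sums of $a$ of length at least some fixed $L'$ are positive. Positivity of the shorter sums is an open condition, and it holds on a subset of $O$ of $\nu$-measure greater than $t/2$. So, for large $i$, the measure $\nu_i$ charges points of $O$ with uniform unstable disks. Apply Lemma~\ref{l.ac} and (H).
\end{proof}

\subsection{Mixing the exponents}\label{s.42}
The next proposition is the main step.

\begin{proposition}\label{p.main}
Let $f$ be generic. Suppose the support of a visible measure has a dominated splitting $E_1\oplus\dots\oplus E_r$, with $r\ge2$ and $E_r$ volume expanding. Then the measure is regular.
\end{proposition}

We use descending induction on $r\le d$, so we assume the proposition for splittings with more bundles. Note that the last bundle of a finer splitting is again volume expanding. Fix a set $U$ from a countable family, and a small open set of maps having a splitting of the given type over $\Lambda(f,U)$.

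A \emph{class} will mean a chain recurrence class of $f|\Lambda(f,U)$. By Conley's theory, the classes form a totally disconnected compact space, and each class of a $C^0$ nearby map lies near one of them. Let $X=X(f)$ be the union of the classes with no finer dominated splitting. It is compact, and it varies upper semi-continuously in the $C^1$ topology. For generic $f$:
\begin{equation}\label{e.nofiner}
\text{no visible measure on $X$ has a finer splitting on its support.}
\end{equation}
Indeed, such a measure would be regular by induction, and its support would be a whole class by Lemma~\ref{l.regular}.

We treat two cases, each with a bundle $G\subset W$ and a function $b$.
\begin{itemize}
\item[I.] The backward frame with $G=W=E_r$, and $b=-\gamma_0$. Here $\gamma_0>0$ is small compared with $\gamma$ and with the rate of volume expansion.
\item[II.] The forward frame with $V=E_r$ and $G=E_j$, $j<r$, and $b=\frac1{\dim G}\log|\det Df|_G|$.
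\end{itemize}
For $0\le k\le\dim G$, put $\psi_k^L=\frac1L\log\|\wedge^kDT^L|_G\|$. This is concave in $k$, and its integrals decrease as $L$ runs over powers of two. Define
$$B_k(f)=\inf_L\max\Big\{0,\ \sup_\nu\int(\psi^L_k-kb)\,d\nu\Big\},$$
where $\nu$ runs over the visible measures on $X(f)$ that are expanding in the frame.

\begin{proposition}\label{p.mix}
In both cases, $B_k(f)=0$ for generic $f$ and all $k$.
\end{proposition}

In Case II this says that the exponents of a visible measure on $X$ coincide within each $E_j$, $j<r$. The two cases have a common proof, but Case II needs the following consequence of Case I.

\begin{lemma}\label{l.tails}
Assume Case I, and let $f$ be generic. There are a gauge $a$ for the forward frame with $V=E_r$, a number $\kappa>0$, and neighborhoods $U_0$ of $X$ and $\cU_0$ of $f$, such that:
\begin{enumerate}
\item[(a)] every visible measure in $U_0$ of a generic $h\in\cU_0$ has $\int a>0$;
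\item[(b)] for every sequence in $\cU_0$, the segments of length $n$ in $U_0$ with all initial sums of $a-s$ negative have volume at most $Ce^{-2\kappa n}$, and the neighbors of gaps of length $n$ have $\Vol_n\le Ce^{-\kappa n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take \eqref{e.gauge} with $\gamma'=\gamma_0/4$. Since $B_1=0$, for large $L$ the measures in the definition of $B_1$ have $\int a\ge\gamma_0/4$. The function $a'=\gamma_0/8-a\circ f^{-1}$ is a backward gauge, and these measures have $\int a'<0$. Also, by Proposition~\ref{p.frames}, every measure that is expanding in the backward frame has $\pi\le0$.

Suppose the first bound in (b) fails for all choices of neighborhoods and constants. Read backwards, the segments in question end at hyperbolic times for $a'$. By \eqref{e.leb}, we can apply Proposition~\ref{p.LD} with non-negative left side and a limit measure on $X$. The components of $\mu_1$ are visible and have $\int a'\ge0$, so $\mu_1=0$. The limit then has $\int a=\gamma_0/8>s$, which is impossible. The second bound follows from Lemma~\ref{l.gap}.

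If (a) fails along a sequence, the measures have $\int a'>0$. Their backward rates are non-negative by Proposition~\ref{p.frames}. Corollary~\ref{c.closed}(b) gives the same contradiction.
\end{proof}

The linear part of the perturbation is a version of the construction in \cite{BV}. Fix $0<k<\dim G$.

\begin{lemma}\label{l.steer}
Given $\vep,p>0$, there are increasing relatively open sets $O_L\subset X$, whose union has full measure for every visible measure on $X$, with the following property. Let $T^{t_0}z\in O_L$ and $\tau>0$. Let $P_0\subset G_{T^{t_0}z}$ have dimension $k$, and let $P_1\subset G_{T^{t_0+L}z}$ have codimension $k$. There are smooth $\ZZ^d$-periodic isotopies $(h_t^\alpha)_{\alpha\in[0,1]}$ of $T_zM$, starting at the identity, for $t_0\le t<t_0+L$, such that:
\begin{enumerate}
\item they preserve each affine plane parallel to $G_z$, and its volume;
\item $D_zT^t\circ Dh^\alpha_t\circ(D_zT^t)^{-1}$ is $C\vep$-close to the identity;
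\item on a compact subset of $\TT^d$ of measure greater than $1-p$, the cocycle perturbed by the $h^1_t$ sends $P_0$ to a plane whose least angle with $P_1$ is less than $\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a segment \emph{steerable} if any $k$-plane in $G$ at its start can be made to meet non-trivially any plane of codimension $k$ at its end, by inserting at each step a rotation of angle at most $\vep$ in a two-plane of $G$. Nearby segments are then steerable with one extra step.

Suppose two planes cannot be made to meet. Their unperturbed trajectories then keep an angle greater than $\vep$. Take unit vectors $v,w$ in them at some time, and suppose that $|DT^nw|\ge|DT^nv|/2$. One rotation turns the direction of $v$ into that of $v+c\vep w$. Each later rotation can multiply the coefficient of the image of $w$ by $1+c\vep$. If $n=n(\vep)$ is large, a last rotation reaches the direction of $DT^nw$, a contradiction. So the first plane dominates the second, with uniform constants. Passing to the limit, if no forward segment of $x$ is steerable, then $G$ has a dominated splitting over $\omega(x)$. By \eqref{e.nofiner}, typical orbits of visible measures contain infinitely many disjoint, robustly steerable segments of bounded length.

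A rotation can be realized on the half-size concentric ball of a small ball, by a twist whose angle depends on the radius. This twist satisfies (1) and (2), as does the isotopy obtained by scaling its angle. Packing small balls realizes the rotation on a fixed proportion $q=q(d)$ of any open subset of the torus.

At the start of a steerable segment of length $n$, divide most of the part not yet treated successfully into small open sets. Choose them so that the current image of $P_0$ is nearly constant on each. On each one, steer toward the pullback of $P_1$. This succeeds, with any prescribed precision, on a compact set of relative measure at least $q^{n+1}$. Later twists are chosen to avoid this set. Let $O_L$ be the set of points whose first $L$ steps contain disjoint, robustly steerable segments with lengths $n_i$ satisfying $\prod(1-q^{n_i+1})<p$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.mix}]
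In Case II use the gauge of Lemma~\ref{l.tails}. In both cases expanding measures have $\pi\le0$, and those with $\pi=0$ are exactly the visible ones.

Consider a limit on $X$ of visible expanding measures of generic maps tending to $f$, or of segments as in Proposition~\ref{p.LD} whose volume is not exponentially small. It has the form
\begin{equation}\label{e.form}
\mu_0+\mu_1,\quad\text{with visible expanding components for $\mu_1$ and }\int(\psi_k^L-kb)\,d\mu_0\le0 .
\end{equation}
In Case II, $\mu_0=0$. In Case I, any invariant measure with $\int a\le0$ has $\int\psi^L_k\le-k\gamma$ per unit mass, and may be put in $\mu_0$.

By \eqref{e.form}, $B_k$ is upper semi-continuous on a residual set. Let $f$ be a continuity point of these restrictions. Since $B_0=B_{\dim G}=0$, it suffices to show that $B_k$ is convex in $k$. Suppose instead that
$$B=B_k,\qquad \Delta=B-\tfrac12(B_{k-1}+B_{k+1})>0 .$$
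We will lower $B_k$ by an amount independent of the size $\vep$ of the perturbation.

Put $c_1=1/(16c_0)$, $p=c_1/20$ and $\theta_1=c_1/10$. Choose $K$ with $\gamma\theta_1K\ge20$ and $\ell\le\theta_1N$. Take $\theta>0$ small in terms of $B$, $\Delta$, $c_1$, $\Theta$ and $\lim\ell/N$. Choose $L$ attaining $B_{k-1},B_k,B_{k+1}$ up to $\theta$, and put
$$\chi=\psi_k^L-kb,\qquad \xi=\psi_k^L-\tfrac12(\psi^L_{k-1}+\psi^L_{k+1})\ge0 .$$
Only now fix an arbitrarily small $\vep$.

\smallskip\noindent\emph{Step 1: the tower.}
Let $\cA$ be the closed convex hull of the visible expanding measures on $X$ and the invariant probabilities on $X$ with $\int\chi\le0$. For $\mu\in\cA$, the visible expanding components have total mass at least $\int\chi\,d\mu/(B+\theta)$. Indeed, this holds on the closure of the generating set by \eqref{e.form}, and it passes to barycenters.

Let $\cK=\{\mu\in\cA:\int\chi\,d\mu\ge B-\theta\}$. For $\mu\in\cK$, all but $O(\theta)$ of the components are visible with $\int\chi\ge B-\Delta/4$. These components have $\int\xi\ge\Delta/2$. Call $x$ \emph{good} if, for some $L_1\le L_2$, we have $x\in O_{L_1}$ and $S_{L_1}\xi>\Delta L_1/3$. By compactness, for large $L_2$ the good points have measure $1-O(\theta)$ for all $\mu\in\cK$.

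Take $H\gg(L+L_2)/\theta$. Call $z$ \emph{active} if fewer than $H/10$ of its first $H$ iterates fail to be good. Apply Lemma~\ref{l.tower} with height $c_0H$. By disjointness, the base points $x$ for which some $T^{cH}x$, $0\le c<c_0$, is inactive have measure $O(\theta)/H$. So there is an open set $\Omega$, whose closure has $c_0H$ disjoint iterates, such that $\mu(\Omega)>c_1/H$ on $\cK$ and these points $T^{cH}x$ are active for all $x\in\overline\Omega\cap X$.

\smallskip\noindent\emph{Step 2: the perturbation.}
An active point $z$ has a good iterate at a time $t_0\in[0.4H,0.6H]$. The sums of $\xi$ over $[0,t_0)$ and $[t_0+L_2,H)$ are both at least $\Delta H/12$. Let $A_0,A_1$ be the derivatives along $G$ over these intervals. Apply Lemma~\ref{l.steer}, taking for $P_0$ the image of the $k$ most expanded directions of $A_0$, and for $P_1$ the $\dim G-k$ least expanded directions of $A_1$.

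If the image of $P_0$ meets $P_1$, the leading term of the $k$-th exterior power of the product vanishes. Every other term contains a factor $\sigma_{k+1}/\sigma_k$, a ratio of singular values of $A_0$ or $A_1$. Moreover,
$$\|\wedge^kA\|\,\frac{\sigma_{k+1}}{\sigma_k}\le\big(\|\wedge^{k-1}A\|\,\|\wedge^{k+1}A\|\big)^{1/2}.$$
So, for small $\tau$, the logarithm of the norm of that exterior power is at most
$$S_H\psi_k^L-\Delta H/12+C(L+L_2)$$
on a closed neighborhood of the compact set in Lemma~\ref{l.steer}(3). Call the phases in this neighborhood \emph{successful}. For all other phases, the same bound holds without the term $\Delta H/12$. By compactness, finitely many such models serve all the active points obtained in Step 1.

Let $U_\delta$ be compact neighborhoods of $X$, shrinking slowly to $X$ as $\delta\to0$, such that each class is inside their interior or disjoint from them. Keep the cells meeting $U_\delta$. On each, use the model of a nearby active point, setting $\Xi_j(\alpha,\cdot)=h^\alpha_{j-1}\circ\dots\circ h^\alpha_0-\mathrm{id}$, where $h_t^\alpha=\mathrm{id}$ at the other times.

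The map $g_\omega$ is $C\vep$-close to $T$ in $C^1$. Up to $o(1)$, the inserted derivatives preserve $G$ and its volume, and act trivially on $TM/G$. Hence the maps $g_\omega$ form an admissible family, and the continuation of $G$ tends to $G$. The finer splittings outside $U_\delta$ persist, so $X(h)\subset U_\delta$ for $h$ near $g_\omega$.

Let $\Sigma$ be the closed set of core points with successful phase. Multiplying the bounds above, for a fixed $L'\gg H/\theta$, for $h$ near $g_\omega$, and for every invariant $\nu$ in $U_\delta$, we get
\begin{equation}\label{e.gain}
\int(\psi^{L'}_{k,h}-kb_h)\,d\nu\le\int\chi\,d\nu-\frac{\Delta H}{12}\,\nu(\Sigma)+\frac\theta4 .
\end{equation}

\smallskip\noindent\emph{Step 3: bad windows.}
Choose a neighborhood $\cN$ of $\cA$ on which $\int\chi<B+2\theta$, and on which $\int\chi\ge B-\theta$ implies that $\Omega$ has measure greater than $c_1/H$. A window of length $n$ in $U_\delta$ is \emph{bad} if one of the following holds:
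\begin{enumerate}
\item[(i)] $e_n\notin\cN$;
\item[(ii)] it has a gap longer than $\ell/4$, and $S_n\chi>(B-\theta)n$;
\item[(iii)] it has no such gap, and at least $2pN/H$ unsuccessful core entries before time $(1-\theta_1)N$.
\end{enumerate}
We claim that there is $\kappa'>0$, independent of small $\delta$, such that for suitable $\omega$ and all $h$ near $g_\omega$, the neighbors of bad windows have $J_n$-integral at most $e^{-\kappa'n}$ on old disks.

For (i), this is Proposition~\ref{p.LD} with \eqref{e.form}.

For (ii), cut at both ends of the longest gap. It fills a proportion at least $\ell/(8N)$ of the window. All three factors in Lemma~\ref{l.prod} are $\lesssim1$. In Case II, the factor of the gap is exponentially small. In Case I, the sum of $\chi$ over the gap is at most $o(n)$. Since $\theta\ll B\ell/N$, one of the other two pieces has length comparable to $n$ and $\chi$-average greater than $B+2\theta$. Its factor is exponentially small as in (i).

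For (iii), a neighbor is $\delta^{9}$-close to the window up to time $(1-\theta_1)N$, by the choice of $K$. Let $\cY_n$ consist of the segments that end at a hyperbolic time, have no gap longer than $\ell/4$, and have at least $2pN/H$ phases outside the compact sets of Lemma~\ref{l.steer}(3) before time $(1-\theta_1)N$. The neighbors in question lie in $Y_n^-$. Lemma~\ref{l.repeat}, with $\beta=0$, gives an exponentially small bound in hypothesis (2) of Proposition~\ref{p.hom}.

For hypothesis (1), change the law of the annealed phases before time $(1-\theta_1)N$: double the density outside these compact sets and normalize. On $\cY_n$, the old law of a marked orbit is at most
$$2^{-2pN/H}(1+p)^{N/H}\le e^{-pN/(3H)}$$
times the new law. For every realization of the phases, the annealed sequences are admissible, so $\Vol_n(\cY_n)\lesssim1$ by Proposition~\ref{p.LD}. Thus the bound in hypothesis (1) is exponentially small too. The claim follows.

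\smallskip\noindent\emph{Step 4: conclusion.}
A window that is not bad satisfies
$$S_n\big(\chi-\tfrac{\Delta H}{12}1_\Sigma\big)\le(B-\theta)n .$$
Indeed, if $S_n\chi>(B-\theta)n$, then $n\le(1+\theta_1)N$ and the window visits $\Omega$ at least $c_1N/H$ times. So it visits $\Sigma$ at least $c_1N/(2H)$ times, while $S_n\chi<(B+2\theta)n$.

Let $h$ be generic and close to $g_\omega$, and let $\nu$ be visible and expanding on $X(h)$. If $\int a\,d\nu\le0$, we are in Case I and $\nu$ contributes nothing to $B_k(h)$. Otherwise there are segments ending at hyperbolic times, with empirical measures tending to $\nu$, whose volume is not exponentially small. Cut them into windows. Every window has a factor $\lesssim1$, and bad ones have exponentially small factors. So on some of these segments the bad windows fill a proportion much smaller than $\theta$. Since $\Sigma$ is closed,
$$\int\chi\,d\nu-\tfrac{\Delta H}{12}\,\nu(\Sigma)\le B-\theta/2 .$$
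By \eqref{e.gain}, $B_k(h)\le B-\theta/4$. As $\theta$ does not depend on $\vep$, this contradicts continuity at $f$.
\end{proof}

\subsection{Removing zero exponents}\label{s.43}
Let $\lambda_j(\nu)$ be the sum of the exponents along $E_j$. For visible measures on $X$, the exponents along $E_r$ are positive, and those within each other $E_j$ coincide. So the next lemma completes the proof of Proposition~\ref{p.main}.

\begin{lemma}
For generic $f$, no visible measure on $X$ has $\lambda_j=0$.
\end{lemma}

\begin{proof}
Assume this for all larger indices $j$, and let $f$ be generic.

\smallskip\noindent\emph{Claim.} Given $\vep_0>0$, each class $\Gamma\subset X$ has a neighborhood with the following property. For each compact set $Z$ in it, each smooth $T$ close enough to $f$ in $C^1$, and each small $\delta$, there is a map $g$ such that:
\begin{itemize}
\item $g$ is $\vep_0$-close to $T$ in $C^1$ and $O(\delta^2)$-close in $C^0$;
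\item $g=T$ outside an $O(\delta)$-neighborhood of $Z$;
\item no generic $h\in\cU_0$ that is $C^1$ close to $g$ near $Z$ has a visible measure in $Z$ with $\lambda_j=0$.
\end{itemize}

The claim implies the lemma. Cover $X$ by finitely many disjoint open and closed unions of classes, each inside one of these neighborhoods. Take disjoint compact neighborhoods $Z$ of them, and make all the perturbations on the same $T$. For $h$ near the resulting map, $X(h)$ lies in the union of the sets $Z$. So the conclusion holds generically in an open set arbitrarily near $f$.

To prove the claim, let $\cG$ be the closed convex hull of the visible measures on $\Gamma$. By Corollary~\ref{c.closed}(b) and Lemma~\ref{l.tails}, the components of its elements are visible. If $\cG$ is empty, the same results allow us to take $g=T$.

A visible measure $\mu$ on $\Gamma$ with $\lambda_j<0$ is regular, so there is at most one. Suppose it exists. All the other visible measures on $\Gamma$ have $\lambda_j\ge0$, and are therefore expanding along $E^u(\mu)\subset E_{j+1}\oplus\dots\oplus E_r$. By compactness, one gauge \eqref{e.gauge} for this bundle is positive on all of $\cG$. Apply Lemma~\ref{l.regular} with this gauge, taking neighborhoods on which $\lambda_j<\lambda_j(\mu)/2$. The number $\vep$ below is so small that our perturbations stay in $\cU_0$, and in $\cU(\mu)$ if $\mu$ exists.

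Suppose the claim fails. Then it fails for sets $Z_i$ accumulating only on $\Gamma$, smooth maps $T_i\to f$, and arbitrarily small $\delta$ for each $i$.

\smallskip\noindent\emph{The perturbation.}
Use the forward frame with $V=E_r$. Take $H$ with $e^{-\gamma H}\ll\vep$. Lemma~\ref{l.tower} gives a set $\Omega$ of measure greater than $c_1/H$ on $\cG$. Build the cells for $T_i$, and keep those within $\delta$ of $Z_i$.

On each cell, choose unit vectors $v_r\in E_r$ and $v_j\in E_j$ at a nearby point of $\Gamma$. Choose dual covectors $l_r,l_j$, each vanishing on the other bundles. Put $v=v_r+v_j$ and $l=l_r-l_j$, so that $l(v)=0$. Take $l$ as the first coordinate, and set
$$\Xi_1=\dots=\Xi_H=\frac{\vep\alpha}{2\pi}\sin(2\pi\vartheta_1)\,v .$$
Up to $o(1)$, the inserted derivative is $I+\tau\,v\otimes l$, where $\tau=\vep\alpha\cos2\pi\vartheta_1$.

As in \cite{BB}, this preserves the Jacobian along $E_j\oplus\dots\oplus E_r$. It multiplies the Jacobian along the continuation of $E_{j+1}\oplus\dots\oplus E_r$ by $1+\tau+O(\vep e^{-\gamma H})$. Here volumes are measured by projection along the complementary bundles, and we use that the preceding $H-1$ steps are unperturbed. So each entry adds $-\log(1+\tau)+O(\vep e^{-\gamma H})$ to the logarithmic growth along $E_j$. The mean of $-\log(1+\tau)$ over the phase is non-negative, and it is at least $\vep^2/4$ in a core.

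\smallskip\noindent\emph{Its effect on all measures of rate zero.}
Let $\cY_n$ consist of the segments within $\delta$ of $Z_i$ that end at a hyperbolic time, have no gap longer than $\ell/4$, and satisfy one of two conditions. Either $e_n$ is not near $\cG$, or the sum of $-\log(1+\tau)$ over the entries is less than $c_1\vep^2n/(8H)$. The tolerance in the first condition tends to zero slowly with $i$.

Here $J=1$. By Proposition~\ref{p.LD} and Azuma's inequality, the annealed volume of $\cY_n$ is exponentially small in $n$, uniformly in small $\delta$. Choose $K=K_i$ so large that it is at most $\delta$.

The distortion of $g_\omega$ on pre-balls is at most $\delta^{-\eta_0}$, where $\eta_0$ is as small as we wish if $\vep$, $\rho$ and the cone are small. Indeed, the $C^2$ norm is at most $\delta^{-3}$. So the differences of logarithmic Jacobians have bounded sum outside the first and last $O(\log(1/\delta))$ steps, and each remaining difference is small. The proof of Lemma~\ref{l.repeat} now gives the bound $\delta^{c'}$ in hypothesis (2), with $c'\gg\eta_0$ independent of $K$. Proposition~\ref{p.hom} provides a map $g_i=g_\omega$ for which $Y_n^-$ has volume at most $\delta^{c'/2}$ on old disks.

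Let $\nu$ be ergodic for $g_i$, supported in $Z_i$, of rate zero, with $\int a\,d\nu\ge0$. Using the gauge $a+s$, we may assume $\int a\,d\nu>0$. Points with all backward sums of $a$ non-negative have unstable disks of uniform size, and these disks are old. By Lemma~\ref{l.ac}, the conditional densities on them are at most $C\delta^{-\eta_0}$. So the set of these points in $\bigcup_nY_n^-$ has $\nu$-measure $o(1/N)$. Likewise, by Lemma~\ref{l.tails}(b), windows with a gap longer than $\ell/4$ fill a proportion $o(1)$ of a typical orbit.

Cut a typical orbit into windows. We conclude, with $c=c_1\vep^2/(10H)$, that
\begin{equation}\label{e.push}
\nu\text{ is $o(1)$-close to }\cG,\qquad\lambda_j(\nu)\ge\int\log|\det Df|_{E_j}|\,d\nu+c ,
\end{equation}
where the integrand is extended continuously.

\smallskip\noindent\emph{The contradiction.}
Take generic maps $h_i$, arbitrarily close to $g_i$ near $Z_i$, with visible measures $\nu_i$ in $Z_i$ such that $\lambda_j(\nu_i)=0$. By Lemma~\ref{l.tails} and Proposition~\ref{p.frames}, these measures have $\int a>0$ and rate zero. Corollary~\ref{c.closed}(b), applied at $g_i$, shows that they satisfy \eqref{e.push} with $c/2$. So a limit $\nu\in\cG$ has $\lambda_j(\nu)<0$. Hence $\mu$ exists, and $\nu\ge t\mu$ for some $t>0$.

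For large $i$, the measure $\nu_i$ is expanding along the continuation of $E^u(\mu)$. By Proposition~\ref{p.frames} it has rate zero in that frame. By Lemma~\ref{l.persist}, we may replace $h_i$ by $C^2$ maps, and $\nu_i$ by ergodic measures of rate zero with the same limit and with $\lambda_j\to0$. Rates depend only on the map near the support, so we may modify these maps away from $Z_i$ to lie in $\cU(\mu)$. Lemma~\ref{l.regular}(c) then gives $\lambda_j(\nu_i)<\lambda_j(\mu)/2$, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{m.A}}\label{s.44}
Take a compact neighborhood $U$ of $\Lambda$ on which the hypotheses persist. By Proposition~\ref{p.main} and Lemma~\ref{l.regular}, each class carries at most one visible measure. If it carries one, it is the support of that measure and a quasi-attractor. Lemma~\ref{l.tails} applies near each class, with its finest dominated splitting.

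There are finitely many visible measures in $U$. Otherwise the supports of distinct ones $\mu_i$ accumulate within one class. By Corollary~\ref{c.closed}(b), this class carries a visible measure $\mu$ and $\mu_i\to\mu$. Lemma~\ref{l.regular}(b) then gives $\mu_i=\mu$ for large $i$, which is absurd. Shrink $U$ so that all visible measures in it are supported in $\Lambda$, and let $i_0$ be their number.

Consider sequences near $f$, and orbits staying in a small neighborhood of a class $\Gamma$. By Lemma~\ref{l.tails}(b), almost every such orbit has infinitely many hyperbolic times. If $\Gamma$ has no visible measure, the segments ending at hyperbolic times have exponentially small volume, by Proposition~\ref{p.LD}. By the Borel--Cantelli lemma, almost every orbit leaves the neighborhood.

Now let $\Gamma=\supp\mu$ with $\mu$ visible, and take a small trapping neighborhood. Proposition~\ref{p.LD} shows that $\{e_n\notin\cV(\mu)\}$ has exponentially small volume there, uniformly over sequences near $f$. To treat an arbitrary time $n$, continue to the next hyperbolic time and use the exponential bound on gaps. It follows, with Lemma~\ref{l.gap}, that the estimates of Lemma~\ref{l.tails}(b) also hold in the forward frame with $V=E^u(\mu)$.

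Work in this frame, and let $h=f$ or let $h$ be $C^2$ and near $f$. By Corollary~\ref{c.closed}(b), the ergodic measures of $h$ of rate zero with $\int a\ge0$ lie in $\cV(\mu)$. So there is only one, namely $\mu^h$, where $\mu^f=\mu$. Apply Proposition~\ref{p.LD} with $T=h$. For every neighborhood $\cV$ of $\mu^h$, the set $\{e_n\notin\cV\}$ has exponentially small volume, uniformly over sequences close enough to $h$. The Borel--Cantelli lemma gives (2) in the trapping neighborhood. It also shows that the basin of $\mu^h$ has full volume there.

By Conley's theory, finitely many of the neighborhoods above suffice: every orbit in $U$ of a sequence near $f$ eventually stays in one of them. This proves the assertions on basins and stability. Pesin's formula holds for the SRB measures $\mu^h$ by \cite{LY}. For $h=f$ it follows from Ruelle's inequality and from the inequality $h_\mu(f)\ge\int\log|\det Df|_{E^u}|\,d\mu$ of \cite{CCE,GYYZ}.

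Finally, let $h$ be any map near $f$. Each of the $i_0$ trapping neighborhoods contains a quasi-attractor of $h$. Conversely, a quasi-attractor in $U$ has arbitrarily small trapping neighborhoods, which have positive volume. So it lies near some $\supp\mu$ and carries a measure in $\cV(\mu)$. It therefore contains the corresponding orbit $P_h$. Hence there are exactly $i_0$ quasi-attractors. \qed

\smallskip
Corollary~\ref{m.B} follows by taking $\Lambda=M$ and the union of the neighborhoods $\cU$.

\section{Examples}

\subsection{Robustly transitive maps and Lorenz attractors}
By \cite{BDP}, robustly transitive diffeomorphisms satisfy the hypothesis of Corollary~\ref{m.B}. Their only quasi-attractor is $M$. So, on a $C^1$ open and dense set of them, every $C^2$ map has a unique physical measure. It has a basin of full volume and varies continuously in the $C^1$ topology. For the Bonatti--Viana examples, this continuity was proved in \cite{GYYZ}.

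The time-one map of a Lorenz attractor has a splitting $E^s\oplus F^{cu}$ with $F^{cu}$ volume expanding. By \cite{GYYZ}, physical measures of nearby diffeomorphisms, when they exist, are close to that of the flow. Theorem~\ref{m.A} shows that they exist and describe almost every orbit in the trapping region, for all $C^2$ maps in an open and dense subset of a $C^1$ neighborhood.

\subsection{Dimension three}
We prove Corollary~\ref{m.C}. Let $f$ be generic with finitely many sinks and sources. Their numbers are then locally constant at $f$, and every other chain class $\Gamma$ has a non-trivial dominated splitting \cite{ABC1}.

Suppose periodic orbits with periods tending to infinity converge to a compact set in the Hausdorff topology. By \cite{BoB}, arbitrarily small perturbations make their exponents equal within each bundle of the finest dominated splitting of that set. Since no new sink can be created, their mean exponent along the last bundle has positive lower limit.

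Let $F$ be the last bundle of the finest splitting of $\Gamma$. Suppose that an ergodic measure $\nu$ on $\Gamma$ has $\int\log|\det Df|_F|\,d\nu\le0$. By \cite{ABC2}, $\nu$ and its support are limits of periodic orbits. So the last bundle of the finest splitting of $\supp\nu$ has positive mean exponent. (If $\nu$ is periodic, this holds because it is not a sink.) That bundle must be a line inside the plane $F$, and the other two exponents are negative. Thus $\nu$ is regular.

By \cite[Proposition 1.4]{Cr}, a regular measure is a limit of homoclinically related periodic measures whose class meets its support. So $\Gamma$ is their homoclinic class. Using horseshoes in it, we get periodic orbits that converge to $\Gamma$ in the Hausdorff topology and to $\nu$ in measure. This contradicts the positive lower limit above.

Hence $F$ is volume expanding, and Theorem~\ref{m.A} applies to every class other than the sinks and sources. Finitely many of the resulting neighborhoods, together with neighborhoods of the sinks and sources, suffice: every orbit of a sequence near $f$ eventually stays in one of them. The conclusions are immediate near sinks, and almost every orbit leaves the neighborhoods of the sources. \qed

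\end{document}
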